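\documentclass[reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\WW}{\mathbb W}
\newcommand{\VV}{\mathbb V}
\newcommand{\fP}{\mathcal P}
\newcommand{\fQ}{\mathcal Q}
\newcommand{\fH}{\mathcal H}
\newcommand{\fE}{\mathcal E}
\newcommand{\fD}{\mathcal D}
\newcommand{\fN}{\mathcal N}
\newcommand{\cZ}{\mathscr Z}
\newcommand{\cF}{\mathfrak F}
\newcommand{\cS}{\mathfrak S}
\newcommand{\err}{\mathfrak e}
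\newcommand{\kin}{\mathsf t}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\Wick}[1]{{:}#1{:}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{$\fP(\Phi)_2$ theory from Bose gases down to the Gross--Pitaevskii scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain the defocusing $\fP(\Phi)_2$ measure of degree $2p$, $p\ge3$, on the unit torus from Bose gases with a $p$-body repulsion. The interaction range $\eps$ may be as small as the Gross--Pitaevskii scale $\lambda^{(p-1)/(2p-4)}$, where $\lambda$ is the inverse temperature. At this scale the gas is dilute and the limiting coupling constant is the $p$-body scattering energy; below it the scattering energy tends to zero. For the Hamiltonian of Nam, Yang and Zhu, who proved convergence for $\eps\ge\lambda^\eta$ with $\eta$ small, we show that their theorem holds if and only if $\eta<1/2$. The convergence results need no sign condition on the Fourier transform of the potential, come with rates, and hold in every Schatten class of exponent larger than one. The main tools are a local kinetic energy which vanishes on polynomials and an entropy bound for correlated trial states.
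\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Write $\Lambda=\RR^2/\ZZ^2$ and $h=1-\Delta$, and denote by $\mu_0$ the law of the complex Gaussian field $u$ on $\Lambda$ with mean zero and covariance $h^{-1}$. To a polynomial $\fP(z)=\sum_{r=0}^pa_r|z|^{2r}$ with $a_p>0$ one attaches the $\fP(\Phi)_2$ measure
\[
\ud\mu_\fP=\cZ_\fP^{-1}e^{-V_\fP}\ud\mu_0,\qquad V_\fP(u)=\sum_{r=0}^pa_r\int_\Lambda\Wick{|u(x)|^{2r}}\ud x .
\]
The normalization $\cZ_\fP$ is finite by Nelson's estimate \cite{Nel66,Sim74,OT18}.

We study how this measure arises from a grand-canonical Bose gas whose $n$-particle Hamiltonian is
\begin{equation}\label{intro}
\lambda\sum_{i=1}^nh_i+g\lambda^p\sum_{i_1,\dots,i_p\ \rm distinct}v^\eps(x_{i_1},\dots,x_{i_p})+\sum_{l=0}^{p-1}\lambda^l\sum_{i_1,\dots,i_l\ \rm distinct}R_l(x_{i_1},\dots,x_{i_l}).
\end{equation}
Here $\lambda\to0$ is the inverse temperature, $v^\eps\ge0$ approximates a contact interaction at range $\eps\to0$, and the $R_l$ are counterterms. The question is how small $\eps$ may be in terms of $\lambda$. The particle density is of order $\lambda^{-1}|\log\lambda|$, so for $\eps=\lambda^\eta$ the gas is dilute precisely when $\eta>1/2$.

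Nonlinear Gibbs measures were first obtained from quantum Gibbs states in \cite{LNR15}, and renormalized nonlocal pair interactions were treated in \cite{LNR21,FKSS22}. The local theory $\Phi^4_2$ was reached by Fr\"ohlich, Knowles, Schlein and Sohinger \cite{FKSS25}, for $\eps$ larger than every power of $\lambda$. Small exponents $\eta$ were allowed in \cite{NZZ25,JR25}, and Liang \cite{Lia26b} recently covered all $\eta<1/2$ for pair potentials of positive type. Less is known for $p\ge3$. Three-body potentials of fixed range are considered in \cite{Lia26a}. The closest earlier work is that of Nam, Yang and Zhu \cite{NYZ26}, who derived $\mu_\fP$ for every $p$, for potentials of positive type and $\eps\ge\lambda^\eta$. Their proof takes $\eta<1/(96p)$. In their Hamiltonian the sums in \eqref{intro} also run over repeated labels.

We prove two things. The theorem of \cite{NYZ26}, with their Hamiltonian, holds for all $\eps\gg\lambda^{1/2}|\log\lambda|^{(p-1)/2}$, and it is false for $\eta\ge1/2$ (Theorem \ref{thm:NYZ}). This threshold belongs to their choice of counterterms. For the Hamiltonian \eqref{intro} with suitable $R_l$, the free energy and all reduced density matrices converge in the whole range
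\[
\eps\gtrsim\lambda^{\eta_p},\qquad \eta_p=\frac{p-1}{2p-4}>\frac12,\qquad p\ge3
\]
(Theorems \ref{thm:main} and \ref{thm:dilute}). For $\Phi^6_2$ this means $\eps\gtrsim\lambda$. The endpoint is the Gross--Pitaevskii scale of the $p$-body problem. There the coefficient $a_p$ is a scattering energy, as in the ground state problem for three-body interactions in $\RR^3$ solved by Nam, Ricaud and Triay \cite{NRT23}.

Three difficulties appear when the gas is dilute. First, the logarithmic lower bound on the interaction, on which \cite{NYZ26} rests, is no longer available. Particles can avoid $p$-body collisions while profiting from the attractive counterterms, and only the kinetic energy prevents this.

Second, the kinetic energy of the free gas is of order $\lambda^{-1}$, whereas we need the free energy up to $o(1)$. We can spend only momenta well above $\lambda^{-1/2}$, and we must do so locally, in regions of arbitrarily high density.

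Third, at the endpoint a trial state has to contain $p$-body correlations. Its entropy, again of order $\lambda^{-1}$, has to be estimated up to $o(1)$.

\section{Setting and main results}\label{sec:setting}

Throughout we put
\[
L=|\log\lambda|,\qquad L_\eps=|\log\eps|,\qquad \tau=\lambda\eps^{-2}.
\]
On the bosonic Fock space $\cF$ over $L^2(\Lambda)$, let $\fN$ be the number operator, $\HH_0=\lambda\,\mathrm d\Gamma(h)$, $Z_0=\Tr e^{-\HH_0}$ and $\Gamma_0=Z_0^{-1}e^{-\HH_0}$. The reduced density matrices of $\Gamma=\bigoplus_n\Gamma_n$ are $\Gamma^{(k)}=\sum_n\binom nk\Tr_{k+1\to n}\Gamma_n$. Set
\[
\gamma=\lambda\Gamma_0^{(1)}=\frac{\lambda}{e^{\lambda h}-1},\qquad \sigma=\Tr\gamma\asymp L,\qquad m=(h\gamma)^{1/2},\qquad \phi=mu .
\]
Thus $\phi$ is a smooth Gaussian field with covariance $\gamma$, and $\EE|\phi(x)|^2=\sigma$. We write $\gamma(x-y)$ and $G(x-y)$ for the integral kernels of $\gamma$ and $h^{-1}$.

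\begin{assumption}\label{ass}
The function $v\ge0$ on $(\RR^2)^p$ is continuous, symmetric and translation invariant. It vanishes when $\diam\{x_1,\dots,x_p\}>R$, it satisfies $v(0)>0$, and $\int v\ud y=1$, where $y=(x_2-x_1,\dots,x_p-x_1)\in\RR^{2p-2}$.
\end{assumption}

This includes all potentials of \cite{NYZ26}, where $\widehat v$ is also required to be nonnegative and to decay. For small $\eps$ we regard $v^\eps=\eps^{2-2p}v(\cdot/\eps)$ as a function on $\Lambda^p$.

An \emph{$l$-body kernel} is a bounded, real, symmetric, translation invariant Borel function $K$ on $\Lambda^l$. For $l=0,1$ it is a number. With $\varrho$ a function or a signed measure, put
\[
\VV_l[K]=\lambda^l\sum_{i_1,\dots,i_l\ \rm distinct}K(x_{i_1},\dots,x_{i_l}),\qquad I_l[K;\varrho]=\int_{\Lambda^l}K\ud\varrho^{\otimes l}.
\]
For $l=0$ both equal $K$. The marginal $\Pi_jK$ is obtained by integrating out all but $j$ variables. Kernels will be compared with
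\[
J_l^\eps=\eps^{2-2l}\,\one\{\diam\{x_1,\dots,x_l\}\le R\eps\}\quad(l\ge1),\qquad J^\eps_0=1.
\]
Fix $g>0$. A family of kernels $f=(f_l)_{l=0}^p$, depending on $\lambda$ and $\eps$, is \emph{admissible} if $f_p=gv^\eps$ and $|f_l|\le L_\eps^AJ_l^\eps$ for $l<p$, with some fixed $A$. It defines
\begin{equation}\label{H}
R_l=\sum_{j=l}^p\binom jl(-\sigma)^{j-l}\Pi_lf_j,\qquad \WW=\sum_{l=0}^p\VV_l[R_l],\qquad \HH_\lambda=\HH_0+\WW ,
\end{equation}
together with $Z_\lambda=\Tr e^{-\HH_\lambda}$ and $\Gamma_\lambda=Z_\lambda^{-1}e^{-\HH_\lambda}$. The formula for $R_l$ is that of \cite{NYZ26}. It says that $\sum_lI_l[R_l;\varrho]=\sum_lI_l[f_l;\varrho-\sigma]$. By Lemma \ref{lem:stab}, $\WW$ is bounded below, so $Z_\lambda<\infty$.

For $p\ge3$, the strength of a collision of $p$ particles and the associated scattering energy are
\begin{equation}\label{b}
\alpha=p!\,g\,\lambda^{p-1}\eps^{4-2p},\qquad b=b(\alpha)=\inf_{\omega\in\dot H^1(\RR^{2p-2})}\int\Big(\alpha^{-1}|\nabla\omega|^2+v|1-\omega|^2\Big)\ud y .
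\end{equation}
Here $\omega$ is viewed as a translation invariant function of $x_1,\dots,x_p$, and $\nabla$ is the gradient in all these variables. By Lemma \ref{lem:scat}, $1-b\asymp\alpha$ for small $\alpha$ and $b\asymp\alpha^{-1}$ for large $\alpha$. We define the Hartree functional and the \emph{effective polynomial} of $\HH_\lambda$ by
\begin{equation}\label{W}
W(\varphi)=b\,I_p[R_p;|\varphi|^2]+\sum_{l<p}I_l[R_l;|\varphi|^2],\qquad \fP_\lambda(z)=\EE\,W(\phi+z),\quad z\in\CC .
\end{equation}
Then $\fP_\lambda$ is a polynomial in $|z|^2$ with leading term $gb|z|^{2p}$. The norm of a polynomial is the largest modulus of its coefficients.

\begin{theorem}\label{thm:main}
Let $p\ge3$, let $v$ satisfy Assumption \ref{ass} and let $f$ be admissible. Let $\lambda,\eps\to0$ in any way such that $\fP_\lambda\to\fP$, where $a_p>0$. Then for every $k\ge1$ and $q>1$ there is $c>0$ such that, with $\err=\|\fP_\lambda-\fP\|+(\lambda+\eps)^c$,
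\begin{gather}
\Big|\log\frac{Z_\lambda}{Z_0}-\log\cZ_\fP\Big|\lesssim\err,\label{c1}\\
\Big\|k!\,\lambda^k\Gamma_\lambda^{(k)}-\int|u^{\otimes k}\rangle\langle u^{\otimes k}|\ud\mu_\fP\Big\|_{\cS^q}\lesssim\err,\label{c2}\\
\Big\|\lambda\big(\Gamma_\lambda^{(1)}-\Gamma_0^{(1)}\big)-\int|u\rangle\langle u|\,(\mathrm d\mu_\fP-\mathrm d\mu_0)\Big\|_{\cS^1}\lesssim\err.\label{c3}
\end{gather}
\end{theorem}

The limit in \eqref{c2} is not trace class, so the range of Schatten exponents is optimal. The hypothesis $gb\to a_p>0$ forces $\alpha\lesssim1$, that is, $\eps\gtrsim\lambda^{\eta_p}$. The next theorem shows that the hypothesis can be met throughout this range.

\begin{theorem}\label{thm:dilute}
Let $p\ge3$, let $v$ satisfy Assumption \ref{ass}, and take $f_l=c_l\Pi_lv^\eps$ with real $c_l$ and $c_p=g$. Let $\lambda,\eps\to0$.
\begin{enumerate}
\item If $gb(\alpha)\to a_p>0$, then $c_0,\dots,c_{p-1}$ can be chosen so that \eqref{c1}--\eqref{c3} hold with $\err=|gb-a_p|+(\lambda+\eps)^c$. This applies to $\eps\gg\lambda^{\eta_p}$ with $a_p=g$, and to $\eps=t\lambda^{\eta_p}$, $t>0$, with $a_p=g\,b(p!\,g\,t^{4-2p})<g$.
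\item Let $g=a_p$, and determine the $c_l$ by Wick ordering alone, that is, by
\[
\EE\sum_lI_l[f_l;|\phi+z|^2-\sigma]=\fP(z),\qquad z\in\CC.
\]
If $\alpha L^p\to0$, then \eqref{c1}--\eqref{c3} hold with $\err=\alpha L^p+(\lambda+\eps)^c$. If $\alpha L^p$ has a finite positive limit, then $Z_\lambda/Z_0$ does not converge to $\cZ_\fP$.
\end{enumerate}
\end{theorem}

We turn to the model of \cite[Section 2]{NYZ26}, in which $a_0=0$. Writing $\xi=\sum_i\delta_{x_i}$, its Hamiltonian is
\begin{equation}\label{HNYZ}
\HH^{\rm NYZ}_\lambda=\HH_0+\sum_{l=0}^pI_l[f_l^\eps;\lambda\xi-\sigma].
\end{equation}
The kernels $f_l^\eps$ are built from $v^\eps$ and $G$. What we need about them is recalled in Section \ref{sec:ct}.

\begin{theorem}\label{thm:NYZ}
Let $p\ge2$, let $v$ satisfy Assumption \ref{ass}, and let $Z_\lambda,\Gamma_\lambda$ be defined by \eqref{HNYZ}.
\begin{enumerate}
\item If $\lambda,\eps\to0$ and $\tau L^{p-1}\to0$, then \eqref{c1}--\eqref{c3} hold with $\err=\tau L^{p-1}+(\lambda+\eps)^c$. In particular, convergence holds for $\eps\ge\lambda^\eta$ with any $\eta<1/2$.
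\item If $\widehat v\ge0$, there is a sequence $\lambda,\eps\to0$ with $\eps\ge\lambda^{1/2}$ along which the left sides of \eqref{c1} and \eqref{c2} do not all tend to zero.
\item If $\eps=\lambda^\eta$ with $\eta>1/2$, then $\log(Z_\lambda/Z_0)\to-\infty$.
\end{enumerate}
\end{theorem}

For $p=2$, $\eps=\lambda^\eta$ and smooth $v$ of positive type, the free energy and Hilbert--Schmidt convergence in part (1) are due to Liang \cite{Lia26b}.

\begin{remark}
We have $gb(\alpha)\lesssim(\eps/\lambda^{\eta_p})^{2p-4}$ uniformly in $g$. Thus below the Gross--Pitaevskii scale the $p$-body coupling disappears, however strong the potential is. We make no assertion about that regime, or about dilute gases with $p=2$. We also do not claim that the power of $L$ in Theorem \ref{thm:NYZ}(1) is optimal.
\end{remark}

\subsubsection*{Strategy of the proof}
As in \cite{FKSS25,NYZ26}, we pass through a Hartree measure, here the one with density
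\[
D=\cZ_\lambda^{-1}e^{-W(\phi)},\qquad \cZ_\lambda=\EE\,e^{-W(\phi)} .
\]
From Liang \cite{Lia26a,Lia26b} we take the idea of writing $\Gamma_0$ as a mixture of coherent states, applying the Golden--Thompson inequality, and comparing $\Gamma_\lambda$ with the mixture reweighted by $D$. Together with a concentration estimate for Poisson processes, this handles ranges down to slightly below $\lambda^{1/2}$.

\smallskip\noindent\textbf{Lower bound in the dilute regime.}
On small squares we keep only the part of $\nabla\psi$ orthogonal to polynomials of a large fixed degree. This form is local, it decreases under subdivision, and removing it changes the free energy by $o(1)$. It replaces the momentum cutoffs used with Dyson's lemma \cite{Dys57} in \cite{LSS05,Sei08,NRT23}. We prove a local exclusion bound for it and control all counterterms by a dyadic covering. This step follows the approach to Lieb--Thirring inequalities in \cite{LS13,LPS15}, and the use of polynomials that cannot vanish on too many diagonals comes from \cite{LLN21}. A Dyson-type lemma then leaves a sum of small commuting operators, one for each square.

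\smallskip\noindent\textbf{Upper bound.}
We use trial states $T\Gamma_0T$, where $T$ is a function of the particle positions. Their relative entropy is at most a classical entropy plus a Dirichlet form, so the remaining computation is probabilistic.

\subsubsection*{Organization of the paper}
Section \ref{sec:cl} treats the Hartree measure, and Section \ref{sec:apriori} collects estimates for the free gas. The free energy and the density matrices are the subject of Sections \ref{sec:fe} and \ref{sec:dm}, which complete the proof of Theorem \ref{thm:main}. Theorems \ref{thm:dilute} and \ref{thm:NYZ} are deduced in Section \ref{sec:ct}. The appendix concerns the scattering solution and the Green function.

\subsubsection*{Notations}
Constants $c,C>0$, and those implicit in $\lesssim$ and $\asymp$, are independent of $\lambda$, $\eps$ and the particle number, and may change at each occurrence. All statements are for $\lambda$ and $\eps$ small. An event has \emph{overwhelming probability} if its complement has probability at most $\exp(-\lambda^{-c})$. The quantum relative entropy is $\fH(\Gamma,\Gamma')=\Tr\Gamma(\log\Gamma-\log\Gamma')$. In Sections \ref{sec:cl}--\ref{sec:dm} the hypotheses of Theorem \ref{thm:main} are in force. They imply
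\begin{equation}\label{standing}
\lambda\tau^{p-2}\asymp\alpha\lesssim1,\qquad b\asymp1,\qquad\eps\gtrsim\lambda,\qquad R_p=gv^\eps,\qquad |R_l|\le L^CJ_l^\eps .
\end{equation}

\section{Convergence of the Hartree measure}\label{sec:cl}

The first lemma is a form of the stability estimates in \cite[Sections 3 and 4]{NYZ26}. It needs no relation between $\eps$ and $\lambda$. Tile $\Lambda$ by equal squares $Q$ of side comparable to $\eps$, so small that $v^\eps\gtrsim\eps^{2-2p}$ on each $Q^p$.

\begin{lem}\label{lem:stab}
Let $K_p=g'v^\eps$ with $g'\asymp1$, and $|K_l|\le B^{p-l}J_l^\eps$ for $l<p$. For every measure $\varrho\ge0$, with $\varrho_Q=\varrho(Q)/|Q|$,
\[
\sum_lI_l[K_l;\varrho]\ge c\sum_Q|Q|\varrho_Q^p-CB^p .
\]
Moreover $\sum_l\VV_l[K_l]\ge-C(B^p+\tau^p)$.
\end{lem}

\begin{proof}
We have $I_p[v^\eps;\varrho]\gtrsim\sum_Q|Q|\varrho_Q^p$. Since boundedly many squares lie within distance $R\eps$ of a given one, $I_l[J_l^\eps;\varrho]\lesssim\sum_Q|Q|\varrho_Q^l$. Young's inequality gives the first claim. For the second take $\varrho=\lambda\xi$. Then $\VV_l[J_l^\eps]\le I_l[J^\eps_l;\varrho]$, and $n(n-1)\cdots(n-p+1)\ge cn^p-C$ gives $\VV_p[v^\eps]\ge c\sum_Q|Q|\varrho_Q^p-C\tau^p$.
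\end{proof}

Let $\pi$ run over the injective maps $\pi:I\to\{1,\dots,l\}$ without fixed points, where $I\subset\{1,\dots,l\}$. Put $|\pi|=|I|$ and $\gamma_\pi=\prod_{i\in I}\gamma(x_i-x_{\pi(i)})$. Wick's theorem reads
\begin{equation}\label{wick}
\prod_{j=1}^l\big(|\phi(x_j)|^2-\sigma\big)=\sum_\pi\gamma_\pi\ \Wick{\prod_{i\notin I}\phi(x_i)\prod_{j\notin\pi(I)}\overline{\phi(x_j)}}\ .
\end{equation}
After the shift $\phi\to\phi+z$, the Wick monomial has mean $|z|^{2(l-|\pi|)}$. Hence
\begin{equation}\label{Q}
\EE\sum_lI_l[f_l;|\phi+z|^2-\sigma]=\fQ^\gamma[f](z):=\sum_l\sum_\pi|z|^{2(l-|\pi|)}\int_{\Lambda^l}f_l\gamma_\pi .
\end{equation}
We define $G_\pi$ and $\fQ^G[f]$ in the same way. By Lemma \ref{lem:green} and H\"older's inequality,
\begin{equation}\label{Jgamma}
\int J_l^\eps\gamma_\pi\lesssim\int J_l^\eps G_\pi\lesssim L_\eps^{|\pi|}.
\end{equation}

\begin{prop}\label{prop:cl}
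We have $\|e^{-W(\phi)}-e^{-V_\fP(u)}\|_{L^2(\mu_0)}\lesssim\err$.
\end{prop}

\begin{proof}
Either $\eps\le\lambda^{1/2}$, and then $L\le2L_\eps$, or else $1-b\lesssim\alpha\lesssim\lambda$. In both cases
\begin{equation}\label{1-b}
(1-b)L^p\lesssim L_\eps^p .
\end{equation}
Therefore $W(\varphi)=\sum_lI_l[f'_l;|\varphi|^2-\sigma]$, where
\[
f'_l=f_l-(1-b)\binom pl\sigma^{p-l}\Pi_lf_p,\qquad f'_p=gbv^\eps,\qquad |f'_l|\le L_\eps^CJ_l^\eps ,
\]
and $\fP_\lambda=\fQ^\gamma[f']$. Put $\bar\eps=\eps+\lambda^{1/2}$, so that $\eps\gtrsim\bar\eps^{\,2}$.

\smallskip\noindent\textbf{Step 1: $L^2$ estimate.}
Insert \eqref{wick} and fix the relative positions, which are $O(\eps)$. The symbol of $m$ satisfies $0\le1-m(k)\lesssim\min(1,\lambda\langle k\rangle^2)$. Hence $|m(k)e^{2\pi ik\cdot y}-1|^2\lesssim(\bar\eps\langle k\rangle)^{1/2}$ for $|y|\lesssim\eps$. In Fourier variables this gives, for $r\ge1$,
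\begin{align*}
&\EE\Big|\int_\Lambda\Big(\Wick{\prod_{j=1}^r\phi(x+y_j)\overline{\phi(x+y'_j)}}-\Wick{|u(x)|^{2r}}\Big)\ud x\Big|^2\\
&\qquad\lesssim\bar\eps^{1/2}\sum_{k_1+\dots+k_{2r}=0}\langle k_1\rangle^{1/2}\prod_{j}\langle k_j\rangle^{-2}\lesssim\bar\eps^{1/2}\,\|\langle k\rangle^{-3/2}\|_{\ell^2}\|G^{2r-1}\|_{L^2}\lesssim\bar\eps^{1/2}.
\end{align*}
Minkowski's inequality, \eqref{Q} and \eqref{Jgamma} now yield
\begin{equation}\label{L2}
\|W(\phi)-V_{\fP_\lambda}(u)\|_{L^2}\le L_\eps^C\,\bar\eps^{1/4}\le\bar\eps^{1/5}.
\end{equation}

\smallskip\noindent\textbf{Step 2: exponential moments.}
This is Nelson's argument. Let $W_N$ be $\sum_lI_l[f'_l;|\phi_N|^2-\EE|\phi_N|^2]$, where $\phi_N$ is the projection of $\phi$ to frequencies $|k|\le N$, with covariance $\gamma_N$. The quantities $\EE W^2$, $\EE WW_N$ and $\EE W_N^2$ are sums over the same graphs. These have no self-contractions and at most $2p$ edges, each carrying $\gamma$ or $\gamma_N$. By the Hausdorff--Young inequality, $\gamma$ and $\gamma_N$ are bounded in $L^{2p}$ and $\|\gamma-\gamma_N\|_{L^{2p}}\lesssim N^{-1/p}$. Since $\|f'_l\|_\infty\le\bar\eps^{-C}$, H\"older's inequality and Lemma \ref{lem:stab} give constants $C_1,C_2$ such that
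\[
\|W-W_N\|_{L^2}\le N^{-c},\qquad W_N\ge-(\log N)^{C_2}\qquad\text{for }N\ge\bar\eps^{-C_1}.
\]
By hypercontractivity \cite{Jan97}, a Gaussian polynomial $X$ of degree at most $2p$ satisfies $\PP(|X|>1)\le C\exp(-c\|X\|_{L^2}^{-1/p})$. Given $t\ge0$, define $N$ by $t=(\log N)^{C_2}$. Compare $W$ with $W_N$ if $N\ge\bar\eps^{-C_1}$, and with $V_{\fP_\lambda}$, using \eqref{L2}, otherwise. In both cases
\[
\PP(W<-t-1)\le\PP(V_{\fP_\lambda}<-t)+C\exp\big(-c\,e^{ct^{1/C_2}}\big).
\]
The function $\fP'\mapsto\EE e^{-4V_{\fP'}}$ is convex, and finite on the open set of polynomials with positive leading coefficient. It is therefore bounded near $\fP$. It follows that $\EE e^{-4W}\lesssim1$.

Finally use $|e^{-x}-e^{-y}|\le|x-y|(e^{-x}+e^{-y})$ and H\"older's inequality. By \eqref{L2} and hypercontractivity, $\|W-V_\fP\|_{L^4}\lesssim\err$, and the claim follows.
\end{proof}

\section{A priori estimates for the free gas}\label{sec:apriori}

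This section and the next use nothing about the $R_l$ except \eqref{standing}. Let
\[
\Xi(\varphi)=e^{-\|\varphi\|^2/2\lambda}\bigoplus_{n\ge0}(\lambda^nn!)^{-1/2}\varphi^{\otimes n}
\]
be the coherent state. A Gaussian integral in each Fourier mode gives the classical identity
\begin{equation}\label{GS}
\Gamma_0=\EE\,|\Xi(\phi)\rangle\langle\Xi(\phi)| .
\end{equation}
In the state $\Xi(\varphi)$ the particle positions form a Poisson process of intensity $|\varphi|^2/\lambda$. From now on $\PP$ is the joint law of $(\phi,\xi)$, where, given $\phi$, the configuration $\xi$ is Poisson with intensity $|\phi|^2/\lambda$. Then $\Tr(X\Gamma_0)=\EE X(\xi)$ for multiplication operators $X$. This is the description of the ideal Bose gas as a Cox process \cite{Mac75}. We shall use Mecke's formula \cite{LP18}:
\begin{equation}\label{mecke}
\EE\big[X(\xi)\VV_l[K]\,\big|\,\phi\big]=\int_{\Lambda^l}K(\mathbf x)\,\EE[X(\xi\cup\mathbf x)\,|\,\phi]\prod_{i=1}^l|\phi(x_i)|^2\ud\mathbf x .
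\end{equation}

\begin{lem}\label{lem:field}
Let $\|\phi\|_*=1+\|\phi\|_\infty+\lambda^{1/2}\|\nabla\phi\|_\infty$. Then $\EE\exp(c\|\phi\|_*^2/L)\lesssim\lambda^{-1}$. Moreover, for each fixed $n$,
\begin{equation}\label{crude}
W\ge-L^C,\qquad|\log\cZ_\lambda|\le L^C,\qquad D\le e^{L^C},\qquad\EE\big[D\|\phi\|_*^n\big]\le L^{C}.
\end{equation}
\end{lem}

\begin{proof}
For each $j$ we have $\lambda^j\EE|\nabla^j\phi(x)|^2\lesssim L$. On a square $Q$ of side $\asymp\lambda^{1/2}$, Sobolev's inequality bounds $\sup_Q(|\phi|^2+\lambda|\nabla\phi|^2)$ by a constant times the average over $Q$ of $\sum_{j\le3}\lambda^j|\nabla^j\phi|^2$. Apply Jensen's inequality and sum over $O(\lambda^{-1})$ squares to get the first claim.

Lemma \ref{lem:stab} gives $W\ge-L^C$, and Jensen's inequality gives $\log\cZ_\lambda\ge-\EE W\ge-L^C$. The last bound follows by splitting according to whether $\|\phi\|_*$ exceeds a large power of $L$.
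\end{proof}

In particular, $\|\phi\|_*\le\lambda^{-c}$ with overwhelming probability, for any $c>0$. We now fix
\[
\kappa=\frac1{100p^2},\qquad\ell=\lambda^{1/2+\kappa}.
\]

\begin{lem}\label{lem:conc}
Let $\eps'\gtrsim\ell$ and $Y=\sum_{l\le p}\VV_l[K_l]$, where $|K_l|\le L^CJ_l^{\eps'}$. Outside an event of probability at most $\exp(-\lambda^{-1/(25p)})$,
\[
\Big|Y(\xi\cup\mathbf x)-\sum_lI_l[K_l;|\phi|^2]\Big|\le\lambda^{1/4}\quad\text{for all sets $\mathbf x$ of at most $p$ points}.
\]
If also $\ell|\nabla K_l|\le L^CJ_l^{\eps'}$, then $\lambda\sum_i|\nabla_iY(\xi)|^2\le\lambda^{1/2}$ outside the same event.
\end{lem}

\begin{proof}
Put $M=\lambda^{-1/(20p)}$ and tile $\Lambda$ by squares of side $\asymp\lambda^{1/2}$. Suppose that each square holds at most $2M$ points. Then a ball of radius $R\eps'$ holds $O(M(1+\eps'^2/\lambda))$ points. Adding or removing one point thus changes $Y$ by at most
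\begin{equation}\label{onepoint}
\lambda L^C(M\lambda^{-2\kappa})^{p-1}\le\lambda^{9/10}/(2M).
\end{equation}
Condition on a field with $\|\phi\|_\infty^2\le cM$, so that the mean number of points in each square is at most $M/10$. The other fields have probability $O(\lambda^{-1}e^{-cM/L})$ by Lemma \ref{lem:field}. Obtain $\hat\xi$ from $\xi$ by emptying every square that holds more than $M$ points. Then $\PP(\hat\xi\ne\xi\,|\,\phi)\lesssim\lambda^{-1}e^{-M/2}$. Since $|Y|\le\lambda^{-C}(1+\#\xi)^p$, the conditional mean of $Y(\hat\xi)$ differs by at most $\lambda$ from that of $Y(\xi)$, which is $\sum_lI_l[K_l;|\phi|^2]$.

The contents of the $O(\lambda^{-1})$ squares are conditionally independent, and changing one of them alters $Y(\hat\xi)$ by at most $\lambda^{9/10}$. By the bounded differences inequality \cite{McD89}, $Y(\hat\xi)$ deviates from its conditional mean by more than $\lambda^{1/4}/2$ with probability at most $2\exp(-c\lambda^{-3/10})$. The points $\mathbf x$ are added using \eqref{onepoint}.

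Finally, if $\hat\xi=\xi$, the count leading to \eqref{onepoint} gives $|\nabla_iY|\le\lambda^{9/10}/(M\ell)$, while $\#\xi\lesssim M/\lambda$. This proves the last claim.
\end{proof}

\section{Convergence of the relative free energy}\label{sec:fe}

We call $\eps\ge\ell$ the \emph{dense} case and $\eps<\ell$ the \emph{dilute} case. In the dilute case we need the scattering solution. With $\omega$ the minimizer in \eqref{b}, put
\[
\omega_\eps=\omega(\cdot/\eps),\qquad w=p!\,g\lambda^pv^\eps,\qquad\beta=p!\,g\lambda^pb\asymp\lambda^p .
\]
Thus $w$ is the interaction energy of $p$ particles. Rescaling Lemma \ref{lem:scat} gives
\begin{gather}
-\lambda\Delta\omega_\eps=w(1-\omega_\eps),\qquad\beta=\int w(1-\omega_\eps)\ud y=\int\big(\lambda|\nabla\omega_\eps|^2+w(1-\omega_\eps)^2\big)\ud y,\label{scat1}\\
0\le\omega_\eps\le1,\qquad|\nabla^j\omega_\eps|\lesssim\lambda^{p-1}(\eps+|y|)^{4-2p-j}\quad(j=0,1).\label{scat2}
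\end{gather}
We set $r=\lambda^{1/2+\kappa/2}$ and use the Lipschitz cutoff $\theta=\min\{1,(2-2\diam\{x_1,\dots,x_p\}/r)_+\}$. It equals $1$ on the support of $w$.

\subsection{Free energy lower bound}

\begin{prop}\label{prop:lower}
Under \eqref{standing}, $-\log(Z_\lambda/Z_0)\ge-\log\cZ_\lambda-\lambda^c$.
\end{prop}

\begin{proof}[Proof in the dense case]
The Golden--Thompson inequality in each particle sector gives $Z_\lambda/Z_0\le\EE e^{-\WW(\xi)}$. Since $b\le1$, Lemma \ref{lem:conc} gives $\WW(\xi)\ge W(\phi)-\lambda^{1/4}$ outside an event of probability at most $\exp(-\lambda^{-1/(25p)})$. On that event we use Lemma \ref{lem:stab}, which gives $\WW\ge-L^C-C\tau^p\ge-C\lambda^{-1/(50p)}$. Hence $Z_\lambda/Z_0\le e^{\lambda^{1/4}}\cZ_\lambda+\exp(-\lambda^{-c})$, and we conclude by \eqref{crude}.
\end{proof}

For the rest of this subsection $\eps<\ell$, so that $\tau\ge\lambda^{-2\kappa}$. For a dyadic length $\rho=2^{-j}$, let $\fD_\rho$ be the standard tiling of $\Lambda$ by squares of side $\rho$. Fix dyadic lengths $s,\eps_1$ and numbers $\delta,k_0$ with
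\[
\delta=\lambda^{\kappa/(200p)},\qquad s\asymp\delta^2\lambda^{1/2},\qquad k_0=\delta^{-1}\lambda^{-1/2},\qquad2R\eps\le\eps_1<4R\eps .
\]
Then
\begin{equation}\label{scales}
\eps_1\ll r\le\lambda^{\kappa/3}s,\qquad(\lambda/s^2)^p\asymp\lambda^{-\kappa/50},\qquad sk_0\asymp\delta .
\end{equation}
Choose an integer $d$, depending only on $p$, such that $k_0(sk_0)^d\le\lambda^{10}$.

For a square $Q$, let $P_Q$ and $P'_Q$ be the orthogonal projections in $L^2(Q)$ onto the polynomials of degree at most $d$ and $d-1$, respectively. For $\psi\in H^1(Q^n)$ define
\[
\kin_Q(\psi)=\sum_{i=1}^n\|(1-P'_Q)_i\nabla_i\psi\|^2,\qquad\fE_Q(\psi)=\lambda\kin_Q(\psi)+\langle\psi,\VV_p[R_p]\psi\rangle .
\]
Let $\kin=\sum_{Q\in\fD_s}\kin_Q$ be the corresponding one-body form on $H^1(\Lambda)$, and define a form on $\cF$ by
\[
\fE=\lambda\,\mathrm d\Gamma(\kin)+\VV_p[R_p].
\]

A \emph{box} is a product $Q_1\times\dots\times Q_N$ of dyadic squares of side at most $s$, any two of which are equal or disjoint. On a box, $\fE_Q$ is understood to act on the variables $x_i$ with $Q_i=Q$, and $n_Q$ is their number. The restriction of a bosonic wave function is symmetric in these variables. For every partition of $\Lambda^N$ into boxes $\mathsf B$,
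\begin{equation}\label{loc}
\fE(\psi)\ge\sum_{\mathsf B}\sum_Q\fE_Q(\psi|_{\mathsf B}).
\end{equation}
Indeed, interactions between different squares are nonnegative and can be dropped. When all variables but one are fixed, the boxes induce a partition of $\Lambda$ which refines $\fD_s$. The distance of $\nabla_i\psi$ to the piecewise polynomials can only decrease under refinement.

\begin{lem}\label{lem:local}
Fix $n$. Let $Q$ have side $\rho\in[\eps_1,s]$, let $\psi\in H^1(Q^n)$, and put $\Phi=P_Q^{\otimes n}\psi$ and $\chi=\psi-\Phi$. Then
\begin{equation}\label{poinc}
\|\nabla\chi\|^2+\rho^{-2}\|\chi\|^2\lesssim\kin_Q(\psi),\qquad\|\Phi\|_\infty+\rho\|\nabla\Phi\|_\infty\lesssim\rho^{-n}\|\psi\| .
\end{equation}
For $1\le l\le\min(n,p)$, with $J_l^\eps$ acting on the first $l$ variables,
\begin{equation}\label{sob}
\int J_l^\eps|\Phi|^2\lesssim\rho^{2-2l}\|\psi\|^2,\qquad
\lambda^l\int J_l^\eps|\chi|^2\lesssim\begin{cases}\lambda\kin_Q(\psi),&l=p,\\ \lambda^{2\kappa}\lambda\kin_Q(\psi),&l<p.\end{cases}
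\end{equation}
\end{lem}

\begin{proof}
For \eqref{poinc} we may rescale to $\rho=1$. If $n=1$, then $\|\psi\|^2_{H^1}=\kin_Q(\psi)+\|P'_Q\nabla\psi\|^2+\|\psi\|^2$. The last two terms are compact on $H^1(Q)$, and $\kin_Q$ vanishes exactly on the range of $P_Q$. The usual compactness argument gives $\|(1-P_Q)\psi\|_{H^1}^2\lesssim\kin_Q(\psi)$. For general $n$ use
\[
\|\chi\|^2\le\sum_i\|(1-P_Q)_i\psi\|^2,\qquad\nabla_i\chi=\nabla_i(1-P_Q)_i\psi+\nabla_i(P_Q)_i\chi ,
\]
and the boundedness of $\nabla P_Q$. The bound on $\Phi$ is the equivalence of norms in finite dimension, and it implies the first part of \eqref{sob}.

For $l\ge3$, apply the H\"older and Sobolev inequalities in $(x_2,\dots,x_l)\in Q^{l-1}$. In these variables $\|J_l^\eps\|_{L^{l-1}}\lesssim\eps^{4-2l}$. With \eqref{poinc} this gives $\lambda^l\int J_l^\eps|\chi|^2\lesssim(\lambda\tau^{l-2})\lambda\kin_Q(\psi)$, and $\lambda\tau^{l-2}\lesssim\tau^{l-p}$ by \eqref{standing}. For $l=2$, the embedding $H^1\subset L^4$ gives the factor $\lambda\rho/\eps\lesssim s$ in place of $\lambda\tau^{l-2}$. For $l=1$ the factor is $\rho^2$.
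\end{proof}

\begin{lem}[Local exclusion]\label{lem:excl}
There is a constant $n_0>p$ with the following property. Let $Q\in\fD_\rho$ with $\eps_1\le\rho\le s$, let $n\ge n_0$, and let $\psi\in H^1(Q^n)$ be symmetric. Then, uniformly in $n$,
\[
\fE_Q(\psi)\gtrsim\lambda^p\rho^{2-2p}\|\psi\|^2,\qquad\text{and}\qquad\fE_Q(\psi)\gtrsim\lambda^p\eps^{2-2p}n^p\|\psi\|^2\ \text{ if }\rho=\eps_1 .
\]
\end{lem}

\begin{proof}
Let $a=2^{-j_0}\eps_1$, and let $U(x_1,\dots,x_p)$ be $a^{2-2p}$ times the indicator that the $p$ points lie in one square of $\fD_a$. For a large fixed $j_0$ we have $U\lesssim v^\eps\lesssim J_p^\eps$. Let $\nu$ be the rank of $P_Q$, and put $n_0=2p\max(4^{j_0},\nu)$. If $\rho=\eps_1$, some square of $\fD_a$ holds at least $4^{-j_0}n\ge2p$ particles. This proves the second bound.

For the first bound we may fix all but $n_0$ variables, so let $n=n_0$. We claim that
\begin{equation}\label{polyexcl}
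\int U|\Phi|^2\gtrsim\rho^{2-2p}\|\Phi\|^2
\end{equation}
for all symmetric $\Phi$ in the range of $P_Q^{\otimes n_0}$. After rescaling to $\rho=1$, the left side runs through a sequence of positive definite forms on a fixed finite-dimensional space, indexed by the dyadic number $a/\rho$. As $a/\rho\to0$, they converge to
\[
\int|\Phi(x,\dots,x,x_{p+1},\dots,x_{n_0})|^2\ud x\ud x_{p+1}\cdots\mathrm dx_{n_0}.
\]
It suffices to show that this limit is positive definite. If it vanishes, then by symmetry $\Phi=0$ whenever $p$ of its arguments coincide. Choose a set $\mathsf Z$ of $\nu$ points such that a polynomial of degree at most $d$ is determined by its values on $\mathsf Z$. Since $n_0>(p-1)\nu$, every element of $\mathsf Z^{n_0}$ has $p$ equal entries. So $\Phi$ vanishes on $\mathsf Z^{n_0}$, and hence identically. This proves \eqref{polyexcl}.

Now write $\psi=\Phi+\chi$ as in Lemma \ref{lem:local}. By \eqref{polyexcl} and \eqref{sob},
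\[
\lambda^p\rho^{2-2p}\|\Phi\|^2\lesssim\lambda^p\int U|\psi|^2+\lambda^p\int J_p^\eps|\chi|^2\lesssim\fE_Q(\psi).
\]
By \eqref{poinc} and \eqref{standing}, $\lambda^p\rho^{2-2p}\|\chi\|^2\lesssim\lambda^p\eps^{4-2p}\kin_Q(\psi)\lesssim\lambda\kin_Q(\psi)$.
\end{proof}

The counterterms have no sign, so we cannot drop their parts that join different squares. Instead we average over translations of the tiling, as in the sliding method of \cite{CLY88}. Let $e_l(\mathbf x)$ be the indicator that $x_1,\dots,x_l$ lie in one square of $\fD_{\eps_1}$, and let $\bar e_l$ be its average over translations. On the support of $J_l^\eps$ we have $\bar e_l\ge(1-R\eps/\eps_1)^2\ge1/4$. For $1\le l<p$ put $\widehat R_l=R_le_l/\bar e_l$. The translation average of $\widehat R_l$ is $R_l$, and
\begin{equation}\label{Rhat}
|\widehat R_l|\le L^CJ_l^\eps,\qquad\int_{Q^l}\widehat R_l=|Q|\int_{\Lambda^l}R_l\quad(Q\in\fD_s).
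\end{equation}
Let $\widehat\HH$ be $\HH_\lambda$ with $R_l$ replaced by $\widehat R_l$ for $1\le l<p$. Since $\Gamma_\lambda$ is translation invariant, $\Tr\widehat\HH\Gamma_\lambda=\Tr\HH_\lambda\Gamma_\lambda$. The Gibbs variational principle gives
\begin{equation}\label{slide}
Z_\lambda\le\Tr e^{-\widehat\HH}.
\end{equation}

We use the factorization $\cF=\bigotimes_{Q\in\fD_s}\cF(L^2(Q))$, and extend the notation $\VV_l$ to $l$-body operators. On the factor $Q$ define
\[
A_Q=\one\{n_Q<n_0\}\sum_{l=1}^{p-1}\VV_l\big[P_Q^{\otimes l}\widehat R_lP_Q^{\otimes l}\big].
\]

\begin{lem}\label{lem:lowerorder}
As quadratic forms, $\sum_{l=1}^{p-1}\VV_l[\widehat R_l]\ge\sum_{Q\in\fD_s}A_Q-\delta^2(\fE+1)$.
\end{lem}

\begin{proof}
Given a configuration, start from $\fD_s$ and repeatedly split into four every square which holds at least $n_0$ particles and has side larger than $\eps_1$. Call the final squares leaves. The configurations with given leaves and a given assignment of particles to leaves form a box, and these boxes partition $\Lambda^N$. On each box, $\VV_l[\widehat R_l]$ is a sum of contributions of single leaves. There are three kinds of leaves.

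\emph{Leaves with $n_Q\ge n_0$.} They have side $\eps_1$. By Lemma \ref{lem:excl}, each contributes at most $L^C\lambda^l\eps^{2-2l}n_Q^l\le L^C\tau^{-1}\fE_Q$ in absolute value. By \eqref{loc} the total is at most $L^C\lambda^{2\kappa}\fE$.

\emph{Leaves with $n_Q<n_0$ and side $\rho<s$.} Apply \eqref{sob} to each of the boundedly many $l$-tuples. The leaf contributes at most $L^C(\lambda^l\rho^{2-2l}+\lambda^{2\kappa}\fE_Q)$. Its parent holds at least $n_0$ particles. So there are at most $4N_{2\rho}$ such leaves of side $\rho$, where $N_{2\rho}$ counts the squares of $\fD_{2\rho}$ with at least $n_0$ particles. Lemma \ref{lem:excl} and \eqref{loc}, now for the uniform tiling $\fD_{2\rho}$, give $\lambda^p\rho^{2-2p}N_{2\rho}\lesssim\fE$. Summing over dyadic $\rho$,
\[
\sum_{\eps_1\le\rho<s}\lambda^l\rho^{2-2l}N_{2\rho}\lesssim\sum_{\rho<s}(\rho^2/\lambda)^{p-l}\,\fE\lesssim\delta^4\fE .
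\]
The total for these leaves is at most $L^C(\delta^4+\lambda^{2\kappa})\fE$.

\emph{Leaves of side $s$.} These are exactly the $Q\in\fD_s$ with $n_Q<n_0$. For each $l$-tuple write $\psi=\Phi+\chi$ in the corresponding $l$ variables. Then
\[
\lambda^l\Big|\int\widehat R_l(|\psi|^2-|\Phi|^2)\Big|\le L^C\lambda^l\int J_l^\eps\big(\lambda^\kappa|\Phi|^2+\lambda^{-\kappa}|\chi|^2\big)\le L^C\lambda^\kappa\big(\lambda^ls^{2-2l}\|\psi\|^2+\fE_Q(\psi)\big).
\]
The terms with $\Phi$ add up to $\sum_QA_Q$. There are $s^{-2}$ squares, so by \eqref{scales} the total error is at most $L^C\lambda^\kappa(\lambda^{-\kappa/50}+\fE)$.

The three errors together are at most $\delta^2(\fE+1)$.
\end{proof}

\begin{lem}[Dyson-type bound]\label{lem:dyson}
Let $Q\in\fD_s$ and $\psi\in H^1(Q^p)$, and put $\Phi_0(z)=(P_Q^{\otimes p}\psi)(z,\dots,z)$. Then
\[
\fE_Q(\psi)\ge\beta\int_Q|\Phi_0|^2-C\lambda^{\kappa/3}\lambda^ps^{2-2p}\|\psi\|^2 .
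\]
\end{lem}

\begin{proof}
Write $\psi=\Phi+\chi$ as before, and put $\vartheta=\lambda^{\kappa/3}$ and $\mathsf n^2=\lambda^ps^{2-2p}\|\psi\|^2$. Let $\Omega\subset Q^p$ be the set of configurations of diameter at most $r$. Since $(1-P'_Q)_i\nabla_i\Phi=0$,
\[
\nabla_i\chi=(1-P'_Q)_i\nabla_i\psi+(P'_Q)_i\nabla_i\chi .
\]
The last term is a polynomial in $x_i$, and the sections of $\Omega$ in $x_i$ have area $O(r^2)$. Its norm in $L^2(\Omega)$ is therefore $O(r/s)\|\nabla_i\chi\|$. By \eqref{poinc} and \eqref{scales},
\begin{equation}\label{omega}
\|\nabla\chi\|_{L^2(\Omega)}\le(1+C\vartheta)\kin_Q(\psi)^{1/2}.
\end{equation}

Use the barycenter $z$ and the relative variables $y$ as coordinates; the Jacobian is $1$. Let $Q'$ be the set of $z\in Q$ at distance more than $r$ from $\partial Q$. For $z\in Q'$, test the equation in \eqref{scat1} against $\theta\chi(z,\cdot)$. As $\nabla\omega_\eps$ is orthogonal to the translation directions, we get
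\[
\beta\Phi_0(z)=\int w(1-\omega_\eps)(\Phi_0+\chi)\ud y-\lambda\int\theta\,\nabla\omega_\eps\cdot\nabla\chi\ud y-\lambda\int\chi\,\nabla\theta\cdot\nabla\omega_\eps\ud y .
\]
Estimate the first two terms jointly by the Cauchy--Schwarz inequality and \eqref{scat1}. For the third, \eqref{scat2} gives $\|\lambda\nabla\theta\cdot\nabla\omega_\eps\|_{L^2(\mathrm dy)}\lesssim\lambda^pr^{1-p}$. Taking the norm in $L^2(Q')$,
\[
X:=\beta^{1/2}\|\Phi_0\|_{L^2(Q')}\le\Big(\int_{Q^p}w|\Phi_0+\chi|^2+\lambda\|\nabla\chi\|^2_{L^2(\Omega)}\Big)^{1/2}+C\lambda^{p/2}r^{1-p}\|\chi\| .
\]
By \eqref{poinc}, the last term is at most $C(\lambda^{1/2}/r)^{p-1}s\,\fE_Q(\psi)^{1/2}\le\vartheta\fE_Q(\psi)^{1/2}$. Also by \eqref{poinc},
\[
\int w|\Phi-\Phi_0|^2\lesssim(\eps/s)^2\mathsf n^2,\qquad X\lesssim\mathsf n,\qquad\beta\int_{Q\setminus Q'}|\Phi_0|^2\lesssim\vartheta\mathsf n^2 .
\]
With \eqref{omega} we obtain $X\le(1+C\vartheta)\fE_Q(\psi)^{1/2}+C\vartheta\mathsf n$. Hence $\fE_Q(\psi)\ge X^2-C\vartheta\mathsf n^2$, and the lemma follows.
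\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower} in the dilute case]
\textbf{Step 1: removing the local kinetic energy.}
Split a one-body function as $\psi=\psi_<+\psi_>$ at $-\Delta=k_0^2$. Iterating Poincar\'e's inequality on each square gives
\[
\kin(\psi_<)^{1/2}\lesssim s^d\|\nabla^{d+1}\psi_<\|\lesssim\lambda^{10}\|\psi\|,
\]
while $\kin(\psi_>)\le\|\nabla\psi_>\|^2$. Since $(x+y)^2\le x^2/(1-\delta)+y^2/\delta$, it follows that
\begin{equation}\label{htilde}
h\ge\tilde h+(1-\delta)^2\kin,\qquad\tilde h:=h-\lambda^{10}-(1-\delta)(-\Delta)\one\{-\Delta>k_0^2\}.
\end{equation}
Let $\tilde Z_0$ and $\tilde\gamma\ge\gamma$ be defined with $\tilde h$ in place of $h$. On the low modes $\tilde\gamma_k-\gamma_k\lesssim\lambda^{10}\langle k\rangle^{-4}$. On the high modes $\lambda\tilde h_k\ge\lambda\delta|2\pi k|^2\ge\delta^{-1}$. Therefore
\[
0\le\log(\tilde Z_0/Z_0)\le\lambda,\qquad\sum_k(\tilde\gamma_k-\gamma_k)^{1/2}\le\lambda^4 .
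\]
Realize the field with covariance $\tilde\gamma$ as $\tilde\phi=\phi+\phi'$, with $\phi'$ independent of $\phi$. The second bound and convexity give $\EE\exp(\lambda^{-4}\|\phi'\|_\infty)\lesssim1$. So $\|\phi'\|_\infty\le\lambda$ with overwhelming probability.

\smallskip\noindent\textbf{Step 2: reduction to commuting operators.}
Let $B_Q$ be the operator on $\cF(L^2(Q))$ with quadratic form $\beta\int_Q|\Phi_0|^2$ on the sector $n_Q=p$, and zero on the other sectors. By \eqref{loc}, Lemma \ref{lem:dyson} and \eqref{scales}, $\fE\ge\sum_QB_Q-\delta^2$. Combining this with \eqref{htilde} and Lemma \ref{lem:lowerorder}, and using $(1-\delta)^2-\delta^2=1-2\delta$,
\[
\widehat\HH\ge\lambda\,\mathrm d\Gamma(\tilde h)+R_0+\sum_{Q\in\fD_s}Y_Q-2\delta^2,\qquad Y_Q=A_Q+(1-2\delta)B_Q .
\]
By Lemma \ref{lem:local}, $\|Y_Q\|\le L^C\lambda^ps^{2-2p}$, so that $\sum_Q\|Y_Q\|^2\le\lambda^{1/2}$.

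Coherent states are product vectors with respect to the squares. Hoeffding's lemma, applied to the spectral measure of $Y_Q$, gives $\langle e^{-Y_Q}\rangle\le\exp(-\langle Y_Q\rangle+\|Y_Q\|^2/2)$ in any state. By \eqref{slide}, the Golden--Thompson inequality and \eqref{GS} for $\tilde h$,
\begin{equation}\label{Psi}
\frac{Z_\lambda}{Z_0}\le e^{\lambda^c}\,\EE e^{-\Psi(\tilde\phi)},\qquad\Psi(\varphi)=R_0+\sum_Q\langle\Xi(\varphi),Y_Q\Xi(\varphi)\rangle .
\end{equation}

\smallskip\noindent\textbf{Step 3: the classical symbol.}
With $m_Q=\lambda^{-1}\int_Q|\varphi|^2$, the definition of $\Xi$ gives
\begin{equation}\label{symbol}
\langle\Xi(\varphi),Y_Q\Xi(\varphi)\rangle=e^{-m_Q}\bigg[(1-2\delta)gb\int_Q|P_Q\varphi|^{2p}+\sum_{l=1}^{p-1}\ \sum_{j<n_0-l}\frac{m_Q^j}{j!}\int_{Q^l}\widehat R_l\prod_{i=1}^l|P_Q\varphi(x_i)|^2\bigg].
\end{equation}
By \eqref{Rhat} the last integral is at most $L^C\int_Q|P_Q\varphi|^{2l}$ in modulus. Young's inequality bounds \eqref{symbol} below by $-L^Ce^{-m_Q}(1+m_Q)^{pn_0}|Q|\ge-L^C|Q|$. Hence $\Psi\ge-L^C$ for all fields.

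Now let $\varphi=\tilde\phi$. With overwhelming probability, $\|\phi\|_*^{2p+2}\le\delta^{-1/2}$ and $\|\phi'\|_\infty\le\lambda$. On this event $m_Q\lesssim\delta^4\|\phi\|_*^2$. Since $P_Q$ fixes constants and is bounded on $L^\infty(Q)$, we also have $|P_Q\tilde\phi(x)-\phi(x')|\lesssim\delta^2\|\phi\|_*$ for $x,x'\in Q$. So \eqref{symbol} and \eqref{Rhat} give
\[
\Psi(\tilde\phi)=gb\int_\Lambda|\phi|^{2p}+\sum_{l=0}^{p-1}\Big(\int_{\Lambda^l}R_l\Big)\int_\Lambda|\phi|^{2l}+O(\lambda^c).
\]
The same expansion holds for $W(\phi)$, because $\phi$ varies by $O(\lambda^\kappa\|\phi\|_*)$ over distances $R\eps$. Thus $\EE e^{-\Psi(\tilde\phi)}\le e^{\lambda^c}\cZ_\lambda+\exp(L^C-\lambda^{-c})$. We conclude by \eqref{Psi} and \eqref{crude}.
\end{proof}

\subsection{Free energy upper bound}

\begin{lem}\label{lem:entropy}
Let $T\ge0$ be a bounded function of the configuration with $\EE T^2=1$. Assume that $T$ is Lipschitz in each particle sector and that $\EE|\nabla T|^2<\infty$. Then
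\[
\fH(T\Gamma_0T,\Gamma_0)\le\EE\big[T^2\log T^2+\lambda|\nabla T|^2\big].
\]
\end{lem}

\begin{proof}
The states $T\Gamma_0T$ and $\Gamma'=\Gamma_0^{1/2}T^2\Gamma_0^{1/2}$ have the same nonzero eigenvalues, hence the same entropy. If $\HH_0\psi=E\psi$, integration by parts gives
\[
\langle T\psi,\HH_0T\psi\rangle=E\|T\psi\|^2+\lambda\int|\nabla T|^2|\psi|^2 .
\]
Summing over an eigenbasis of $\Gamma_0$ yields $\Tr(\HH_0T\Gamma_0T)=\Tr(\HH_0\Gamma')+\lambda\EE|\nabla T|^2<\infty$. Therefore
\[
\fH(T\Gamma_0T,\Gamma_0)=\fH(\Gamma',\Gamma_0)+\lambda\EE|\nabla T|^2 .
\]
It remains to show $\fH(\Gamma',\Gamma_0)\le\EE[T^2\log T^2]$. This is the monotonicity of relative entropy under Petz's map $X\mapsto\Gamma_0^{1/2}X\Gamma_0^{1/2}$; see \cite{OP93}. Explicitly, suppose $T^2=\sum_jt_j\one_{E_j}$ for a finite partition $(E_j)$, and put $S_j=\Gamma_0^{1/2}\one_{E_j}\Gamma_0^{1/2}$. Joint convexity and homogeneity give
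\[
\fH\Big(\sum_jt_jS_j,\sum_jS_j\Big)\le\sum_j\fH(t_jS_j,S_j)=\sum_j\PP(E_j)\,t_j\log t_j .
\]
The general case follows by uniform approximation and lower semicontinuity.
\end{proof}

Let $\widehat\Gamma=\EE\big[D\,|\Xi(\phi)\rangle\langle\Xi(\phi)|\big]$.

\begin{prop}\label{prop:upper}
Under \eqref{standing}, there is a state $\Gamma$ such that
\[
\fH(\Gamma,\Gamma_0)+\Tr(\WW\Gamma)\le-\log\cZ_\lambda+\lambda^c,\qquad\|\Gamma-\widehat\Gamma\|_{\cS^1}\le\lambda^c .
\]
\end{prop}

\begin{proof}
\textbf{Step 1: a smooth function of $\xi$ which reproduces $D$.}
Let $\zeta$ be a smooth even probability density supported in the unit disc, and let $\zeta_\ell=\ell^{-2}\zeta(\cdot/\ell)$. Put $K_p=bR_p*\zeta_\ell^{\otimes p}$, $K_l=R_l*\zeta_\ell^{\otimes l}$ for $l<p$, and $Y=\sum_l\VV_l[K_l]$. These kernels satisfy both hypotheses of Lemma \ref{lem:conc} with $\eps'=C\max(\eps,\ell)$. Since $\|\zeta_\ell*|\phi|^2-|\phi|^2\|_\infty\lesssim\lambda^\kappa\|\phi\|_*^2$,
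\[
\sum_lI_l[K_l;|\phi|^2]=W(\phi)+O(L^C\lambda^\kappa\|\phi\|_*^{2p}).
\]
Choose $B=L^C$ with $W\ge-B$, and set
\[
T_0=\cZ_\lambda^{-1/2}\exp\big(-\tfrac12\max(Y,-B)\big)\le e^{L^C}.
\]
By Lemmas \ref{lem:field} and \ref{lem:conc}, with overwhelming probability,
\begin{equation}\label{T0}
T_0(\xi\cup\mathbf x)^2=(1+O(\lambda^c))D\quad\text{whenever }\#\mathbf x\le p,\qquad\lambda|\nabla T_0(\xi)|^2\le\lambda^{1/2}D .
\end{equation}
Everywhere we have $|\nabla T_0|\le e^{L^C}(1+\#\xi)^p$. By the Cauchy--Schwarz inequality, the exceptional event contributes at most $\exp(-\lambda^{-c})$ to each expectation below. In particular $\lambda\EE|\nabla T_0|^2\lesssim\lambda^{1/2}$.

\smallskip\noindent\textbf{Step 2: short-range correlations.}
In the dense case let $F=1$ and $K_*=R_p$. In the dilute case put $f_*=1-\theta\omega_\eps$ and
\[
F(\xi)=\min_{S\subset\xi,\ \#S=p}f_*(S),\qquad K_*=\frac{\lambda|\nabla f_*|^2+wf_*^2}{p!\,\lambda^p},
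\]
with $F=1$ if $\#\xi<p$. Taking a minimum, in the spirit of Dyson's nearest-neighbour function \cite{Dys57}, avoids cross terms. Indeed, almost everywhere $\nabla F=\nabla f_*(S)$ for a minimizing $S$, and $F\le f_*(S)$ for every $S$. So in both cases
\begin{equation}\label{Kstar}
\lambda|\nabla F|^2+F^2\VV_p[R_p]\le\VV_p[K_*].
\end{equation}
In the dilute case, \eqref{scat1} and \eqref{scat2} give $\int K_*=gb+O(\lambda^{p-1}r^{4-2p})=gb+O(\lambda^{1/2})$, and $K_*\ge0$ has range at most $r$. In the dense case $1-b\lesssim\alpha\le\lambda^{1/2}$. In both cases
\begin{equation}\label{Kstar2}
I_p[K_*;|\phi|^2]=b\,I_p[R_p;|\phi|^2]+O(\lambda^{\kappa/2}\|\phi\|_*^{2p}).
\end{equation}

We claim that, uniformly in sets $\mathbf x$ of at most $p-1$ points,
\begin{equation}\label{1-F}
\EE[1-F(\xi\cup\mathbf x)\,|\,\phi]\lesssim\lambda^\kappa\|\phi\|_*^{2p}.
\end{equation}
Only the dilute case needs proof. Bound $1-F$ by $\sum_S(\theta\omega_\eps)(S)$, and let $j\le p-1$ be the number of points of $S$ taken from $\mathbf x$. By \eqref{scat2}, the sets with $j=0$ contribute at most $\|\phi\|_*^{2p}\lambda^{-p}\int\theta\omega_\eps\ud y\lesssim\|\phi\|_*^{2p}r^2/\lambda$. For $j\ge1$, let $y'\in\RR^{2(p-j)}$ be the positions of the Poisson points of $S$ relative to one of its fixed points. Then \eqref{scat2} gives $\omega_\eps\lesssim\lambda^{p-1}\eps^{2-2j}|y'|^{2-2(p-j)}$. These sets contribute at most a constant times
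\[
\|\phi\|_*^{2p}\,\lambda^{j-p}\,\lambda^{p-1}\eps^{2-2j}r^2=\|\phi\|_*^{2p}\,\tau^{j-1}r^2\lesssim\|\phi\|_*^{2p}\,r^2/\lambda ,
\]
by \eqref{standing}. Since $r^2/\lambda=\lambda^\kappa$, this proves \eqref{1-F}.

\smallskip\noindent\textbf{Step 3: the free energy.}
Let $K$ be an $l$-body kernel with $l\le p$ and $\|K\|_{L^1}\le L^C$. By \eqref{mecke}, \eqref{T0} and \eqref{crude},
\begin{equation}\label{mean}
\EE\big[T_0^2\,\VV_l[K]\big]=\EE\big[D\,I_l[K;|\phi|^2]\big]+O(\lambda^c).
\end{equation}
By \eqref{1-F}, the same holds with $F^2T_0^2$ in place of $T_0^2$ if $l<p$. In particular $\mathsf z:=\EE[F^2T_0^2]=1+O(\lambda^c)$. Put $T=\mathsf z^{-1/2}FT_0$ and $\Gamma=T\Gamma_0T$.

We have $F\le1$ and $|\log D|\le L^C\|\phi\|_*^{2p}$. So \eqref{T0}, \eqref{1-F} and \eqref{crude} give
\[
\EE[T^2\log T^2]\le\mathsf z^{-1}\EE[F^2T_0^2\log T_0^2]-\log\mathsf z\le\EE[D\log D]+\lambda^c .
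\]
Next, $|\nabla(FT_0)|^2\le(1+\lambda^{1/4})T_0^2|\nabla F|^2+2\lambda^{-1/4}|\nabla T_0|^2$. Together with \eqref{Kstar}, \eqref{Kstar2} and \eqref{mean}, this gives
\[
\EE\big[\lambda|\nabla T|^2+T^2\WW\big]\le\EE[DW(\phi)]+\lambda^c .
\]
Since $\EE[D\log D+DW]=-\log\cZ_\lambda$, Lemma \ref{lem:entropy} proves the first assertion.

For the second, \eqref{GS} shows that $\Gamma$ and $\widehat\Gamma$ are the averages of $|\psi\rangle\langle\psi|$ for $\psi=T\Xi(\phi)$ and $\psi=D^{1/2}\Xi(\phi)$, respectively. Hence
\[
\|\Gamma-\widehat\Gamma\|_{\cS^1}\le2\big(\EE|T(\xi)-D^{1/2}|^2\big)^{1/2}\le\lambda^c ,
\]
again by \eqref{T0}, \eqref{1-F} and \eqref{crude}.
\end{proof}

For the state of Proposition \ref{prop:upper} we have
\[
0\le\fH(\Gamma,\Gamma_\lambda)=\fH(\Gamma,\Gamma_0)+\Tr(\WW\Gamma)+\log(Z_\lambda/Z_0).
\]
Propositions \ref{prop:lower} and \ref{prop:upper} and Pinsker's inequality therefore give
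\begin{equation}\label{QC}
\Big|\log\frac{Z_\lambda}{Z_0}-\log\cZ_\lambda\Big|\le\lambda^c,\qquad\|\Gamma_\lambda-\widehat\Gamma\|_{\cS^1}\le\lambda^c .
\end{equation}
With Proposition \ref{prop:cl}, this proves \eqref{c1}.

\section{Convergence of density matrices}\label{sec:dm}

\begin{proof}[Proof of \eqref{c2} and \eqref{c3}]
Condition \eqref{standing} is preserved when $R_1$ is replaced by $R_1-1$. Applying \eqref{QC} and \eqref{crude} to both Hamiltonians gives $\Tr(e^{\lambda\fN}\Gamma_\lambda)\le e^{L^C}$. Hence $\Tr((\lambda\fN)^{2k}\Gamma_\lambda)\le L^{C}$. The same moment bound holds for $\widehat\Gamma$, by \eqref{crude}. Both states commute with $\fN$, so the Cauchy--Schwarz inequality over the particle sectors gives
\begin{equation}\label{rdm}
\lambda^k\|\Gamma_\lambda^{(k)}-\widehat\Gamma^{(k)}\|_{\cS^1}\le\|\Gamma_\lambda-\widehat\Gamma\|_{\cS^1}^{1/2}\big(\Tr(\lambda\fN)^{2k}(\Gamma_\lambda+\widehat\Gamma)\big)^{1/2}\le\lambda^c .
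\end{equation}

Write $u=S\mathsf w$, where $S=h^{-1/2}$ and $\mathsf w$ is complex white noise. For real $X\in L^2(\mu_0)$ put $M_k(X)=\EE[X|\mathsf w^{\otimes k}\rangle\langle\mathsf w^{\otimes k}|]$. By hypercontractivity,
\[
|\langle\psi,M_k(X)\psi\rangle|\le\|X\|_{L^2}\|\langle\psi,\mathsf w^{\otimes k}\rangle\|_{L^4}^2\lesssim\|X\|_{L^2}\|\psi\|^2 .
\]
So $\|M_k(X)\|\lesssim\|X\|_{L^2}$. If $\EE X=0$, then $\|M_1(X)\|_{\cS^2}\le\|X\|_{L^2}$ by Bessel's inequality, since the variables $\mathsf w_i\overline{\mathsf w_j}-\delta_{ij}$ are orthonormal.

Let $D_\fP=\mathrm d\mu_\fP/\mathrm d\mu_0$. Then
\begin{align*}
k!\lambda^k\widehat\Gamma^{(k)}&=(mS)^{\otimes k}M_k(D)(mS)^{\otimes k},&\int|u^{\otimes k}\rangle\langle u^{\otimes k}|\ud\mu_\fP&=S^{\otimes k}M_k(D_\fP)S^{\otimes k},\\
\lambda(\widehat\Gamma^{(1)}-\Gamma_0^{(1)})&=mS\,M_1(D-1)\,mS,&\int|u\rangle\langle u|\,(\mathrm d\mu_\fP-\mathrm d\mu_0)&=S\,M_1(D_\fP-1)\,S .
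\end{align*}
Proposition \ref{prop:cl} gives $\|D-D_\fP\|_{L^2}\lesssim\err$. For $q>1$ we have $S\in\cS^{2q}$. Also $\|(1-m)S\|_{\cS^{2q}}\lesssim\lambda^c$, because $0\le1-m\le\min(1,\lambda h)$. Apply H\"older's inequality for Schatten norms, with exponents $(2q,\infty,2q)$ in the first line and $(4,2,4)$ in the second. Together with \eqref{rdm}, this proves \eqref{c2} and \eqref{c3}, and completes the proof of Theorem \ref{thm:main}.
\end{proof}

\begin{remark}\label{rem:p2}
In the dense case, the assumption $p\ge3$ was used only to define and estimate $b$. Hence Theorem \ref{thm:main} also holds for $p=2$ and $\eps\ge\ell$, with $b=1$.
\end{remark}

\section{Counterterms and thresholds}\label{sec:ct}

By \eqref{W} and \eqref{Q}, an admissible family $f$ has the effective polynomial
\begin{equation}\label{Peff}
\fP_\lambda=\fQ^\gamma[f]-(1-b)g\,\mathcal S,\qquad\mathcal S(z)=\EE\,I_p[v^\eps;|\phi+z|^2].
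\end{equation}
Since $0\le\gamma(x)\le\sigma$, Wick's theorem shows that $\mathcal S$ is monic in $|z|^2$, that its coefficient of $|z|^{2j}$ is $O(L^{p-j})$, and that $\sigma^p\le\mathcal S(0)\le p!\,\sigma^p$.

\begin{proof}[Proof of Theorem \ref{thm:dilute}]
The kernel $\Pi_lv^\eps$ contributes to $\fQ^\gamma$ a monic polynomial of degree $l$ in $|z|^2$. Its coefficients are $O(L_\eps^l)$ by \eqref{Jgamma}. Solving a triangular system, we can thus make $\fQ^\gamma[f]$ equal to any polynomial with leading term $g|z|^{2p}$. The resulting family is admissible if that polynomial has norm at most $L_\eps^C$.

For (1), prescribe $\fQ^\gamma[f]=\fP+(gb-a_p)|z|^{2p}+(1-b)g\mathcal S$, which is allowed by \eqref{1-b}. Then $\|\fP_\lambda-\fP\|=|gb-a_p|$, and Theorem \ref{thm:main} applies.

In (2), $\fP_\lambda=\fP-(1-b)g\mathcal S$ with $1-b\asymp\alpha$. So $\|\fP_\lambda-\fP\|\lesssim\alpha L^p$, which gives the first claim. If $\alpha L^p$ has a finite positive limit, then along a subsequence $\fP_\lambda\to\fP-c_*$ for a constant $c_*>0$. By Theorem \ref{thm:main}, $Z_\lambda/Z_0\to e^{c_*}\cZ_\fP$ along this subsequence.
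\end{proof}

We now recall two facts about the kernels $f^\eps=(f_l^\eps)$ in \eqref{HNYZ}. First, $f_p^\eps=a_pv^\eps$. For $l<p$, the symmetric kernel $f_l^\eps$ is a linear combination, with constant coefficients, of terms $\Pi_l\big(v^\eps\prod G(x_i-x_j)\big)$. Each product has at most $p-l$ factors, and no factor joins two of the first $l$ points \cite[Sections 2 and 3.1]{NYZ26}. H\"older's inequality therefore gives
\begin{equation}\label{K1}
|f_l^\eps|\lesssim L_\eps^{p-l}J_l^\eps .
\end{equation}

Second, let $u_N$ be a frequency truncation of $u$, and define $f_l^{\eps,N}$ with the covariance of $u_N$ in place of $G$. By \cite[Lemma 3.2]{NYZ26} and the definitions following it, the difference
\[
\sum_lI_l\big[f_l^{\eps,N};\Wick{|u_N|^2}\big]-\sum_{j=1}^pa_j\int_{\Lambda^j}\Pi_jv^\eps\ \Wick{\prod_{i=1}^j|u_N(x_i)|^2}
\]
is a sum of integrals of deterministic kernels against differences of two Wick monomials, which differ only in the position of one field. This identity is algebraic and uses only the symmetry and translation invariance of $v$. After the shift $u_N\to u_N+z$, each such difference has mean zero. Taking expectations and letting $N\to\infty$, we obtain
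\begin{equation}\label{K2}
\fQ^G[f^\eps]=\fP .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:NYZ}]
In Steps 1--3 we assume $\eps\ge\lambda^{1/2}$, so that $\tau\le1$ and $L_\eps\le L$.

\smallskip\noindent\textbf{Step 1: removing repeated labels.}
Put $\varrho=\lambda\xi-\sigma$. The operator $\WW$ in \eqref{H} equals $\sum_l\int_{\ne}f_l\ud\varrho^{\otimes l}$, where the integral is over pairwise distinct points. Decompose the integrals in \eqref{HNYZ} according to which variables coincide. A block of $n\ge2$ coinciding variables carries the measure $\lambda^n\xi=\lambda^{n-1}(\varrho+\sigma)$.

Hence $\HH_\lambda^{\rm NYZ}$ has the form \eqref{H} with $g=a_p$ and $f=f^\eps+\tilde f$. Each term of $\tilde f_j$ is obtained from some $f_l^\eps$ by making $n\ge1$ identifications of variables, integrating out $i\le n$ variables, symmetrizing, and multiplying by $\lambda^n\sigma^i$. Here $j=l-n-i$. By \eqref{K1}, such a term is bounded by
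\begin{equation}\label{ftilde}
C\,\tau^nL^iL_\eps^{p-l}J_j^\eps .
\end{equation}
We have $\tau L\le1$ if $\eps\ge\lambda^{1/4}$, and $L\le4L_\eps$ otherwise. So $f$ is admissible.

\smallskip\noindent\textbf{Step 2: the effective polynomial.}
By \eqref{Jgamma}, the term \eqref{ftilde} contributes $O(\tau^nL^{p-n})$ to $\fQ^\gamma[f]$. Thus $\|\fQ^\gamma[\tilde f]\|\lesssim\tau L^{p-1}$.

Next, expand $\gamma_\pi-G_\pi$ telescopically. Each term has one factor $(\gamma-G)(x_i-x_j)$ and at most $l-1$ factors bounded by $CG$. Integrate first over the variables other than $x_i,x_j$, using H\"older's inequality, and then apply Lemma \ref{lem:green}. This gives $\int J_l^\eps|\gamma_\pi-G_\pi|\lesssim\tau L^{l-1}$. By \eqref{K1} and \eqref{K2}, $\|\fQ^\gamma[f^\eps]-\fP\|\lesssim\tau L^{p-1}$. Since $1-b\lesssim\lambda$, \eqref{Peff} yields
\[
\|\fP_\lambda-\fP\|\lesssim\tau L^{p-1}+\lambda L^p .
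\]
Part (1) now follows from Theorem \ref{thm:main} and Remark \ref{rem:p2}.

\smallskip\noindent\textbf{Step 3: the exponent $1/2$.}
Write $\Pi_2v^\eps=v_2^\eps(x_1-x_2)$. Its Fourier coefficients are $\widehat v_2(\eps k)$, where $\widehat v_2=\widehat v(\cdot,0,\dots,0)\ge0$ is continuous and $\widehat v_2(0)=1$. Up to $O(\lambda L)$, the coefficient of $|z|^{2p-2}$ in $\fP_\lambda-\fP$ comes from one contraction or one identification in $f_p^\eps$. It equals
\[
a_p\,p(p-1)\Big[\int v_2^\eps(\gamma-G)+\frac\lambda2v_2^\eps(0)\Big]=a_p\,p(p-1)\sum_{k\in\ZZ^2}\widehat v_2(\eps k)\Big(\frac\lambda2\coth\frac{\lambda h_k}2-\frac1{h_k}\Big),
\]
where $h_k=1+4\pi^2|k|^2$. All terms are nonnegative. For $\eps=\lambda^{1/2}$ and a small constant $c$, there are $\asymp\lambda^{-1}$ terms with $c\le\eps|k|\le2c$, and each is $\gtrsim\lambda$. So $\|\fP_\lambda-\fP\|\ge c_*$ at $\eps=\lambda^{1/2}$, for some $c_*>0$.

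The same norm is continuous in $\eps$, and it tends to zero at $\eps=\lambda^{1/4}$. We can thus choose $\eps\in[\lambda^{1/2},\lambda^{1/4}]$ for which it equals $c_*$. Along a subsequence, $\fP_\lambda\to\fP'\ne\fP$, with the same leading coefficient. By Theorem \ref{thm:main}, \eqref{c1} and \eqref{c2} hold with $\fP'$.

Suppose that all the limits agreed with those for $\fP$. By phase invariance, $e^{-V_{\fP'}}-e^{-V_\fP}$ would then be orthogonal in $L^2(\mu_0)$ to all polynomials in the Fourier modes, and hence zero. This is impossible, since the Wick powers are nonzero and mutually orthogonal. This proves (2).

\smallskip\noindent\textbf{Step 4: exponents above $1/2$.}
Let $\eps=\lambda^\eta$ with $\eta>1/2$. Apply the first bound of Lemma \ref{lem:stab} to the measure $\lambda\xi$, with $B=CL$. Its averages over the squares are either $0$ or $\gtrsim\tau$. Hence
\[
\HH_\lambda^{\rm NYZ}\ge\HH_0+M\lambda\fN-CL^p,\qquad M=\min(c\tau^{p-1},\lambda^{-1})\ge\lambda^{-c}.
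\]
It follows that
\[
\log\frac{Z_\lambda}{Z_0}\le CL^p-\sum_k\log\frac{1-e^{-\lambda(h_k+M)}}{1-e^{-\lambda h_k}} .
\]
All terms of the sum are positive, and each of the $\asymp M$ terms with $h_k\le M$ is at least a positive constant. So the right side is at most $CL^p-cM\to-\infty$, which proves (3).
\end{proof}

\appendix
\section{The scattering solution and Green function estimates}

The first lemma is standard; see \cite{NRT23} for three particles in $\RR^3$.

\begin{lem}\label{lem:scat}
Let $p\ge3$. The problem \eqref{b} has a unique minimizer $\omega$, which is symmetric and satisfies
\[
0\le\omega\le1,\qquad-\Delta\omega=\alpha v(1-\omega),\qquad b=\int v(1-\omega)\ud y,
\]
and $|\nabla^j\omega|\lesssim\alpha(1+|y|)^{4-2p-j}$ for $j=0,1$. The function $b$ is continuous with values in $(0,1)$. Moreover $1-b\asymp\alpha$ as $\alpha\to0$, and $b\asymp\alpha^{-1}$ as $\alpha\to\infty$.
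\end{lem}

\begin{proof}
The functional is strictly convex and coercive on $\dot H^1(\RR^{2p-2})$, and truncating $\omega$ to $[0,1]$ does not increase it. This gives existence, uniqueness, symmetry, the range of $\omega$ and the equation. Testing the equation against $\omega$ gives the formula for $b$.

In the variables $y$, the operator $-\Delta$ is elliptic with constant coefficients in dimension $2p-2\ge4$. Its fundamental solution $\mathsf G$ is positive and homogeneous of degree $4-2p$, and $\omega=\alpha\,\mathsf G*(v(1-\omega))$. This gives the pointwise bounds. It also gives $1-b=\int v\omega>0$ and $1-b=\alpha\int v\,\mathsf G*v+O(\alpha^2)$. Finally, $\alpha b(\alpha)$ is positive, concave and nondecreasing. It is bounded, as one sees from a test function equal to $1$ on the support of $v$.
\end{proof}

\begin{lem}\label{lem:green}
We have $0\le\gamma(x)\lesssim G(x)\lesssim1+|\log|x||$, and $\int_\Lambda|\gamma-G|\,G^j\lesssim\lambda L^j$ for each $j\ge0$.
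\end{lem}

\begin{proof}
Let $\mathsf p_t$ be the heat kernel on $\Lambda$. For $x\ne0$ put $E(t)=e^{-t}\mathsf p_t(x)$. Then $E(0)=0$ and
\[
G(x)=\int_0^\infty E(t)\ud t,\qquad\gamma(x)=\lambda\sum_{n\ge1}E(n\lambda).
\]
The logarithmic bound on $G$ follows from the first formula. The bound $\gamma\lesssim G$ follows from $\mathsf p_{n\lambda}\le2\mathsf p_t$ for $n\lambda\le t\le(n+1)\lambda$.

We also have $|\partial_t^n\mathsf p_t|\lesssim t^{-n}\mathsf p_{2t}$ for $n=1,2$. The error bound for the trapezoidal rule gives
\[
|\gamma-G|(x)\lesssim\lambda^2\int_0^\infty|E''|\lesssim\lambda^2|x|^{-4}.
\]
For $|x|^2\le\lambda$ we use instead
\[
|\gamma-G|(x)\le\int_0^\lambda E+\lambda\int_\lambda^\infty|E'|\lesssim1+\log(\lambda/|x|^2).
\]
Integrating these two bounds against $G^j$ proves the last claim.
\end{proof}

\begin{thebibliography}{FKSS25}

\bibitem[CLY88]{CLY88} J. G. Conlon, E. H. Lieb, and H.-T. Yau. The $N^{7/5}$ law for charged bosons. {\em Comm. Math. Phys.} 116 (1988), 417--448.

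\bibitem[Dys57]{Dys57} F. J. Dyson. Ground-state energy of a hard-sphere gas. {\em Phys. Rev.} 106 (1957), 20--26.

\bibitem[FKSS22]{FKSS22} J. Fr\"ohlich, A. Knowles, B. Schlein, and V. Sohinger. The mean-field limit of quantum Bose gases at positive temperature. {\em J. Amer. Math. Soc.} 35 (2022), 955--1030.

\bibitem[FKSS25]{FKSS25} J. Fr\"ohlich, A. Knowles, B. Schlein, and V. Sohinger. The Euclidean $\phi^4_2$ theory as a limit of an interacting Bose gas. {\em J. Eur. Math. Soc.} 27 (2025), 4399--4468.

\bibitem[Jan97]{Jan97} S. Janson. {\em Gaussian Hilbert Spaces}. Cambridge University Press, 1997.

\bibitem[JR25]{JR25} L. Jougla and N. Rougerie. $\Phi^4_2$ theory limit of a many-body bosonic free energy. arXiv:2512.10704, 2025.

\bibitem[LLN21]{LLN21} S. Larson, D. Lundholm, and P. T. Nam. Lieb--Thirring inequalities for wave functions vanishing on the diagonal set. {\em Ann. H. Lebesgue} 4 (2021), 251--282.

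\bibitem[LP18]{LP18} G. Last and M. Penrose. {\em Lectures on the Poisson Process}. Cambridge University Press, 2018.

\bibitem[LNR15]{LNR15} M. Lewin, P. T. Nam, and N. Rougerie. Derivation of nonlinear Gibbs measures from many-body quantum mechanics. {\em J. \'Ec. polytech. Math.} 2 (2015), 65--115.

\bibitem[LNR21]{LNR21} M. Lewin, P. T. Nam, and N. Rougerie. Classical field theory limit of many-body quantum Gibbs states in 2D and 3D. {\em Invent. Math.} 224 (2021), 315--444.

\bibitem[Lia26a]{Lia26a} H. Liang. Nonlocal cubic density Gibbs measures from bosonic Gibbs states with three-body interactions. arXiv:2607.23041, 2026.

\bibitem[Lia26b]{Lia26b} H. Liang. An upper-symbol approach to $\Phi^4_d$ limits of Bose gases. arXiv:2609.26518, 2026.

\bibitem[LSS05]{LSS05} E. H. Lieb, R. Seiringer, and J. P. Solovej. Ground-state energy of the low-density Fermi gas. {\em Phys. Rev. A} 71 (2005), 053605.

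\bibitem[LPS15]{LPS15} D. Lundholm, F. Portmann, and J. P. Solovej. Lieb--Thirring bounds for interacting Bose gases. {\em Comm. Math. Phys.} 335 (2015), 1019--1056.

\bibitem[LS13]{LS13} D. Lundholm and J. P. Solovej. Hardy and Lieb--Thirring inequalities for anyons. {\em Comm. Math. Phys.} 322 (2013), 883--908.

\bibitem[Mac75]{Mac75} O. Macchi. The coincidence approach to stochastic point processes. {\em Adv. Appl. Probab.} 7 (1975), 83--122.

\bibitem[McD89]{McD89} C. McDiarmid. On the method of bounded differences. In {\em Surveys in Combinatorics, 1989}, pp. 148--188. Cambridge University Press, 1989.

\bibitem[NRT23]{NRT23} P. T. Nam, J. Ricaud, and A. Triay. The condensation of a trapped dilute Bose gas with three-body interactions. {\em Probab. Math. Phys.} 4 (2023), 91--149.

\bibitem[NYZ26]{NYZ26} P. T. Nam, Z. Yang, and X. Zhu. $\fP(\Phi)_2$ theory from many-body quantum Gibbs states. arXiv:2607.23084, 2026.

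\bibitem[NZZ25]{NZZ25} P. T. Nam, R. Zhu, and X. Zhu. $\Phi^4_3$ theory from many-body quantum Gibbs states. arXiv:2502.04884, 2025.

\bibitem[Nel66]{Nel66} E. Nelson. A quartic interaction in two dimensions. In {\em Mathematical Theory of Elementary Particles}, pp. 69--73. M.I.T. Press, 1966.

\bibitem[OT18]{OT18} T. Oh and L. Thomann. A pedestrian approach to the invariant Gibbs measures for the 2D defocusing nonlinear Schr\"odinger equations. {\em Stoch. Partial Differ. Equ. Anal. Comput.} 6 (2018), 397--445.

\bibitem[OP93]{OP93} M. Ohya and D. Petz. {\em Quantum Entropy and Its Use}. Springer, 1993.

\bibitem[Sei08]{Sei08} R. Seiringer. Free energy of a dilute Bose gas: lower bound. {\em Comm. Math. Phys.} 279 (2008), 595--636.

\bibitem[Sim74]{Sim74} B. Simon. {\em The $P(\phi)_2$ Euclidean (Quantum) Field Theory}. Princeton University Press, 1974.

\end{thebibliography}
\end{document}
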